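\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}

\title{Rank-independent bounds for subfactor projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the projection of a free factor $B$ of $F_n$ to the free factor complex of a free factor $A$ has diameter at most $8$ whenever it is defined, and at most $4$ when $A$ has rank $2$. These bounds are optimal in every rank. We also prove the Behrstock inequality with constant $13$. Finally, we show that the free factor complexes are uniformly hyperbolic, and deduce the Bounded Geodesic Image Theorem with a constant that does not depend on $n$.
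\end{abstract}
\maketitle

\section{Introduction}

Subfactor projections were introduced by Bestvina and Feighn \cite{BFproj} as an $\Out(F_n)$ counterpart of the subsurface projections of Masur and Minsky \cite{MM}. Taylor \cite{Tay} found the exact conditions under which a free factor $B$ has a bounded projection $\pi_A(B)$ to the free factor complex $\FF(A)$ of a free factor $A$. Under these conditions he obtained a version of Behrstock's inequality \cite{Be} and a Bounded Geodesic Image Theorem.

The constants in these three results depend on $n$ and are not computed. For surfaces the corresponding constants are absolute. In the case of the Bounded Geodesic Image Theorem this is due to Webb \cite{Webb}, and it rests on the uniform hyperbolicity of curve graphs \cite{Aou,Bow,CRS,HPW}. In this paper we remove the dependence on $n$ from all three results, and we find the best possible diameter bound. Our first theorem sharpens \cite[Theorem 1.1]{Tay}.

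\begin{theorem}\label{main}
Let $A$ and $B$ be proper free factors of $F_n$ with $\rank(A)\ge 2$. Then either
\begin{enumerate}
\item $A$ is conjugate into $B$,
\item $A$ and $B$ are disjoint, or
\item $\pi_A(B)\subset\FF(A)$ has diameter at most $8$, and at most $4$ if $\rank(A)=2$.
\end{enumerate}
For every $n$ and every such $A$, some $B$ attains the bound in $(3)$. Moreover, if $A$ and $B$ are overlapping factors of rank at least $2$ and $G$ is a marked graph, then
$$\min\{d_A(B,G),\,d_B(A,G)\}\le 13.$$
\end{theorem}

Here two factors are \emph{disjoint} if they are represented by disjoint subgraphs of some marked graph, and they \emph{overlap} if they are not disjoint and neither is conjugate into the other. The proof tells us which term in the minimum is small: $d_A(B,G)\le 13$ whenever the core graph of $A$ over $G$ has at least as many edges as that of $B$.

To treat geodesics we need uniform control of the free factor complex $\FF_n$ itself. Its hyperbolicity is a theorem of Bestvina and Feighn \cite{BFhyp}, and there are further proofs and generalizations in \cite{KR,HiHo,HM}. As far as we know, all previous bounds on the hyperbolicity constant depend on $n$.

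\begin{theorem}\label{introhyp}
There is a constant $\delta$ such that $\FF_n$ is $\delta$-hyperbolic for every $n\ge 3$.
\end{theorem}

The proof does not use the earlier hyperbolicity theorems. We fix a basis of $F_n$ and compare two free factors by the longest word that can be read in both of their core graphs. This length behaves like a Gromov product. The comparisons lose factors that are polynomial in $n$, but such losses cost only a bounded distance in $\FF_n$. A similar principle underlies Aougab's proof for curve graphs \cite{Aou}. As an application we obtain the following.

\begin{theorem}\label{introBGI}
There is a constant $M$, independent of $n$, with the following property. If $A$ is a proper free factor of $F_n$ of rank at least $2$ and every vertex of a geodesic $\gamma$ in $\FF_n$ has a projection to $\FF(A)$, then $\diam(\pi_A(\gamma))\le M$.
\end{theorem}

The diameter bound is proved with the labelled Whitehead graphs of Guirardel and Horbez \cite{GH}, which Clay and Uyanik \cite{CU} used to bound a different projection. Sections \ref{diameter} and \ref{behrstock} also use a combinatorial form of surgery along innermost discs of spheres \cite{HV,Sta99}. Hamenst\"adt and Hensel \cite{HaHe} use such discs to define their submanifold projections.

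We do not claim that the constant $13$ is optimal, and we have not computed $\delta$ or $M$. As in \cite{Tay}, all projections here go to free factor complexes. We prove nothing about uniformity for the free splitting complex.

\section{Background}\label{background}

Free factors are nontrivial and proper unless we say otherwise, and we often identify them with their conjugacy classes. For $n\ge3$, the graph $\FF_n$ has a vertex for each free factor, and its edges are given by inclusion up to conjugation. For $n=2$ it is the Farey graph, in which two factors are adjacent if they have conjugates that generate $F_2$. A nontrivial element is \emph{simple} if it lies in a free factor. We regard a simple element as a vertex of $\FF_n$, namely the smallest free factor containing it.

A \emph{marked graph} $G$ is a finite connected graph with all valences at least $2$, together with an identification of $\pi_1(G)$ with $F_n$ up to conjugation. We write $\vol(G)$ for the number of its edges. A \emph{natural edge} is the closure of a component of the complement of the vertices of valence at least $3$. There are at most $2n-2$ such vertices and at most $3n-3$ natural edges. Embedded loops of $G$ represent primitive elements.

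A \emph{free splitting} is a minimal action on a nontrivial simplicial tree $T$ with trivial edge stabilizers. Every free splitting is a collapse of the universal cover $\tilde G$ of a marked graph. For an edge $e$ of $T$, let $T_e$ be the result of collapsing all edges outside the orbit of $e$, and let $\ell_e(g)$ be the translation length of $g$ in $T_e$. If $\ell_e(g)=1$, then $F_n=V*\langle g\rangle$ for a vertex group $V$ of $T_e$. If $g\ne1$ and $\ell_e(g)=0$, then the smallest free factor containing $g$ is elliptic in $T_e$. We let $\pi(T)\subset \FF_n$ be the set of vertex groups of the trees $T_e$, and we set $\pi(G)=\pi(\tilde G)$.

If a free factor $A$ is not elliptic in $T$, then $T^A$ denotes its minimal subtree. The core graph $A|G=\tilde G^A/A$ immerses in $G$, and $A$ is \emph{embedded} in $G$ if this immersion is injective. When $\rank(A)\ge2$, we put $\pi_A(T)=\pi(T^A)$ and $\pi_A(G)=\pi(A|G)$. These are subsets of $\FF(A)$.

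We say that $B$ \emph{meets} $A$ if $A$ is not conjugate into $B$ and the two are not disjoint. Otherwise $B$ \emph{misses} $A$. If $B$ meets $A$, then
$$\pi_A(B)=\bigcup\{\pi_A(G): B\text{ is embedded in }G\}.$$
This definition is clearly equivariant. The set $\pi_A(B)$ contains $\pi_A(T)$ for every $T$ in which $B$ is elliptic and $A$ is not. In \cite{Tay} the projection is also described as the union of the $\pi_A(T)$ over splittings $T$ having $B$ as a vertex group. The examples of Section \ref{sharp} lie in this smaller union, so Theorem \ref{main} holds with either description. Finally, $d_A(X,Y)$ is the diameter of $\pi_A(X)\cup\pi_A(Y)$ in $\FF(A)$.

\begin{lemma}\label{ball}
Let $e$ be an edge of a free splitting $S$ of a free group of rank $r\ge2$, and let $a$ be a primitive element with $\ell_e(a)\le1$.
\begin{enumerate}
\item If $k$ is primitive and $\ell_e(k)=0$, then $d(a,k)\le2$. If $r=2$, then $d(a,k)\le1$.
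\item Every $V\in\pi(S)$ satisfies $d(a,V)\le4$. The bound improves to $3$ if $\ell_e(a)=0$, and to $2$ if $r=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), either $a$ and $k$ are conjugate into one vertex group of $S_e$, or they have conjugates that belong to a common basis. The bounds follow, since vertex groups are cyclic when $r=2$.

For (2), let $V$ be a vertex group of $S_u$, and collapse all edges of $S$ outside the orbits of $u$ and $e$. In the resulting graph of groups, $V$ is carried by a connected subgraph with no edge other than possibly $e$. If this subgraph has a nontrivial vertex group, then $V$ contains a primitive $k$ with $\ell_e(k)=0$, and we apply (1). Otherwise $V=\langle k\rangle$ with $\ell_e(k)=1$. Then we apply (1) to compare both $k$ and $a$ with a primitive element that is elliptic in $S_e$. If $\ell_e(a)=0$, we take this element to be $a$.
\end{proof}

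We compare two splittings by the partitions that they induce on $\partial F_n$, as in \cite{SS}. An oriented edge $x$ of a free splitting is also an edge of any refinement $\tilde G$. The ends of $\tilde G$ that lie in front of $x$ form a nonempty clopen set $[x]\subset\partial F_n$, which does not depend on the refinement. The reversed edge $\bar x$ gives the complement of $[x]$. A \emph{direction} at a vertex $v$ is an oriented edge starting at $v$. If $v$ has stabilizer $A$, then $\partial F_n$ is the disjoint union of $\partial A$ and the sets $[y]$, where $y$ ranges over the directions at $v$.

An edge $t$ \emph{splits} a subset of $\partial F_n$ if both $[t]$ and $[\bar t]$ intersect it. Thus an edge of $T$ lies in $T^A$ exactly when it splits $\partial A$. Edges $t$ and $x$ of two splittings \emph{cross} if $t$ splits both $[x]$ and $[\bar x]$. This relation is symmetric, and two edges of the same tree never cross.

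\begin{lemma}\label{leaf}
Let $t$ be an edge of a free splitting, and let $R$ be another free splitting. Then $t$ crosses finitely many edges of $R$.
\begin{enumerate}
\item If $t$ crosses some edge, there are a vertex $v$ of $R$ and a direction $x$ at $v$ such that $t$ crosses $x$ and splits $[y]$ for no other direction $y$ at $v$.
\item If $t$ crosses no edge and $R=\tilde G$, there is a vertex $v$ such that $t$ splits $[y]$ for no direction $y$ at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $R=\tilde G$. Since $[t]$ is clopen, there is a finite subtree $K$ such that $t$ splits $[y]$ for no edge $y$ leaving $K$. If $K$ is minimal, its edges are exactly those that $t$ crosses. This proves (2). It also proves finiteness for every $R$, by passing to a refinement.

For (1), let $v$ be a leaf of the convex hull of the crossed edges, and let $x$ be the direction into the hull. For any other direction $y$ at $v$, the edge $t$ splits $[\bar y]\supset[x]$ but does not cross $y$. Hence it does not split $[y]$.
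\end{proof}

\section{Diameter bounds}\label{diameter}

The diameter bound comes from a single element of $A$ that is short in every splitting used to define $\pi_A(B)$.

\begin{proposition}\label{center}
Suppose that $B$ meets $A$. There is a primitive element $a\in A$ with the following property. For every free splitting $T$ of $F_n$ in which $B$ is elliptic and $A$ is not, some edge $e$ of the $A$-tree $T^A$ has $\ell_e(a)\le1$.
\end{proposition}

\begin{proof}
If $B$ is conjugate into $A$, any primitive element of such a conjugate will do. Otherwise, let $F$ be a free factor of least rank, possibly $F_n$ itself, that contains $A$ and a conjugate of $B$. Replace $B$ by this conjugate.

No free splitting of $F$ has both $A$ and $B$ elliptic. Indeed, if they fixed vertices in one orbit then $F$ would not have least rank, and if they fixed vertices in different orbits then they would be disjoint. Since $T$ may be replaced by $T^F$, we work in $F$ from now on. Choose $b\in B$ lying in no proper free factor of $B$. Then $b$ is hyperbolic in every free splitting of $F$ in which $A$ is elliptic.

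Among the free splittings of $F$ with a single orbit of vertices and vertex group $A$, choose $R$ so that the translation length of $b$ is least. Let $v$ be the vertex fixed by $A$. The \emph{Whitehead graph} $W$ has a vertex for each direction at $v$. It has an edge for each coset $g\langle b\rangle$ such that the axis of $gbg^{-1}$ passes through $v$, and this edge joins the two directions taken by the axis. The group $A$ acts freely on $W$ with finite quotient, and the vertex $x$ has valence $\ell_x(b)$.

Let $P$ be a nonempty set of directions at $v$ lying in distinct $A$-orbits. We can pull $P$ off $v$, equivariantly, onto a new vertex joined to $v$ by a new edge $w$. Call the resulting splitting $R_P$. In it, $\ell_w(b)$ equals the number $\kappa(P)$ of edges of $W$ with exactly one endpoint in $P$. Since $A$ is elliptic in $R_P$, we have
\begin{equation}\label{positive}
\kappa(P)>0.
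\end{equation}

The vertices of a component of $W$ with trivial stabilizer would violate \eqref{positive}. Hence some embedded cycle of $W/A$ does not lift to a cycle. It lifts to a line $\lambda\subset W$ that is invariant under an element $a\ne1$ of $A$, and $\lambda$ meets each $A$-orbit of vertices in at most one $\langle a\rangle$-orbit.

Now let $T$ be as in the statement. We claim that there are an edge $t$ of $T^A$ and a direction $x$ at $v$ such that $t$ splits $[y]$ for no direction $y\ne x$ at $v$. If no edge of $T$ crosses an edge of $R$, any $t$ in $T^A$ works, because $t$ splits $[\bar y]\supset\partial A$ for every $y$. Otherwise, take $t$ and $x$ from Lemma \ref{leaf}(1), translated so that $x$ starts at $v$. In both cases, divide the directions other than $x$ into
$$P=\{y:[y]\subset[t]\}\qquad\text{and}\qquad Q=\{y:[y]\subset[\bar t]\}.$$
Since $b$ is elliptic in $T$, no edge of $W$ joins $P$ to $Q$.

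To prove the claim we must show, in the second case, that $t$ splits $\partial A$. Suppose not, and orient $t$ so that $[t]\cap\partial A=\emptyset$. Then $P\ne\emptyset$, because $t$ splits $[\bar x]$. For $1\ne h\in A$, the sets $[t]$ and $h[t]$ come from edges of the same tree and both avoid $\partial A$, so they are nested or disjoint. If they were nested, iterating $h$ or $h^{-1}$ would show that the closed set $[t]$ contains a fixed point of $h$. So they are disjoint. As $[t]$ intersects $[x]$, it follows that the directions in $P\cup\{x\}$ lie in distinct $A$-orbits. Counting the edges of $W$ at $x$ gives
$$\kappa(P)+\kappa(P\cup\{x\})=\ell_x(b).$$
By \eqref{positive}, both terms on the left are smaller than $\ell_x(b)$. For one of the two choices $P'=P$ and $P'=P\cup\{x\}$, exactly one end of the edge $x$ is moved in passing from $R/F$ to $R_{P'}/F$. For that choice, collapse the orbit of $x$ in $R_{P'}$. The result has a single orbit of vertices and vertex group $A$, and the length of $b$ has changed by $\kappa(P')-\ell_x(b)<0$. This contradicts the choice of $R$ and proves the claim.

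Suppose that $h\in A$ and that $ht$ lies on the axis of $a$ in $T^A$. Then $ht$ separates the two fixed points of $a$ in $\partial F$. As $y$ tends to the two ends of $\lambda$, the sets $[y]$ converge to these fixed points. Hence $\lambda$ visits both $hP$ and $hQ$, and so it passes through $hx$. This confines $h$ to a single coset $\langle a\rangle h_0$. Thus $\ell_t(a)\le1$ in $T^A$.

If $a$ is primitive, we are done. If not, then $\ell_t(a)=0$ for all the edges $t$ found above, and we replace $a$ by a primitive element of the smallest free factor of $A$ that contains it.
\end{proof}

\begin{theorem}\label{diam}
Suppose that $B$ meets $A$, and let $a$ be as in Proposition \ref{center}. Then $\pi_A(B)$ lies in the ball of radius $4$ about $a$, or of radius $2$ if $\rank(A)=2$. In particular, its diameter is at most $8$, or at most $4$ if $\rank(A)=2$.
\end{theorem}

\begin{proof}
Let $B$ be embedded in $G$, and let $T$ be the splitting obtained by collapsing $B|G$. Then $A$ is not elliptic in $T$, and $T^A$ is a collapse of $\tilde G^A$. By Proposition \ref{center}, some edge $e$ of $A|G$ has $\ell_e(a)\le1$. Now apply Lemma \ref{ball}(2).
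\end{proof}

Adjacent vertices of $\FF_n$ can be embedded in a common marked graph. So if both meet $A$, their projections intersect. Consequently, for a path $C_0,\dots,C_k$ in $\FF_n$ all of whose vertices meet $A$,
\begin{equation}\label{lip}
d_A(C_0,C_k)\le 8(k+1).
\end{equation}

\section{The Behrstock inequality}\label{behrstock}

Throughout this section $B$ meets $A$, and $r=\rank(A)\ge2$. As in \cite{BFproj,Tay}, we follow $A|G$ along a sequence of graphs on which it changes by folds. The new point is that $\vol(B|G)$ controls the number of these folds.

Let $x$ be a direction at a vertex $v$ of a marked graph, and partition the other directions at $v$ into nonempty sets $P$ and $Q$. The associated \emph{elementary unfolding} replaces $v$ by two vertices, carrying $P$ and $Q$ respectively. It replaces $x$ by two edges $x_P$ and $x_Q$, which start at these vertices and have a common terminal vertex. The result is a marked graph with one more edge, and folding $x_P$ with $x_Q$ recovers the original graph.

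Call a marked graph $G$ \emph{terminal} if there are a splitting $T'$, in which $B$ is elliptic and $A$ is not, and an edge $u$ of $(T')^A$ such that $\ell_u(c)\le1$ for every embedded loop $c$ of $A|G$. This inequality holds in the following situation:
\begin{itemize}
\item[$(*)$] there is a vertex $w$ of $\tilde G^A$ such that $u$ splits $[y]$ for no direction $y$ of $\tilde G^A$ at $w$.
\end{itemize}
Indeed, for $h\in A$, the edge $hu$ can then separate the fixed points of $c$ only if the axis of $c$ passes through $hw$. An embedded loop visits the image of $w$ at most once.

\begin{lemma}\label{terminal}
For every marked graph $G$ there is a terminal graph $G^*$ such that $A|G^*$ is obtained from $A|G$ by at most $(2r-2)(\vol(B|G)-1)$ elementary unfoldings.
\end{lemma}

\begin{proof}
Fix a splitting $T$ in which $B$ is elliptic and $A$ is not. Suppose that $G$ is not terminal. Then some edge of $T$ crosses an edge of $\tilde G$. For otherwise Lemma \ref{leaf}(2), applied to an edge of $T^A$, would give $(*)$. Take $t$, $v$ and $x$ from Lemma \ref{leaf}(1). Divide the other directions $y$ at $v$ into $P$ and $Q$, according as $[y]\subset[t]$ or $[y]\subset[\bar t]$. Both sets are nonempty. Let $G'$ be the associated elementary unfolding of $G$.

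We first check that the total number of edges of $T$ crossing $x_P$ or $x_Q$, counted with multiplicity, is smaller than the number crossing $x$. Note that $[\bar x_P]=[t]\setminus[x]$ and $[\bar x_Q]=[\bar t]\setminus[x]$. An edge $t'$ of $T$ cannot cross both $x_P$ and $x_Q$, since it would then cross $t$. Suppose that $t'$ crosses one of them but does not cross $x$. Then it does not split $[x]$, so we may orient it with $[x]\subset[\bar t']$. Now $[t']$ intersects both $[\bar x_P]$ and $[\bar x_Q]$, and $t$ splits $[x]$. Again $t'$ would cross $t$. Finally, $t$ itself crosses $x$ but neither $x_P$ nor $x_Q$.

The other edges of $G$ define the same partitions of $\partial F_n$ as before. So the total number of crossings with $T$ decreases, and repeating the step $G\mapsto G'$ leads to a terminal graph. It remains to see what one step does to the two core graphs.

No translate of $\tilde G^B$ contains directions of both $P$ and $Q$, because $B$ is elliptic in $T$. Hence the immersion $B|G\to G$ lifts to $G'$, and $B|G'=B|G$. Let $\theta(G)$ be the number of edges in the image of $B|G\to G$. Then $1\le\theta(G)\le\theta(G')\le\vol(B|G)$.

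Say that a translate $h\tilde G^A$ is \emph{cut} if it contains directions of both $P$ and $Q$. A cut translate contains $x$, since otherwise $(*)$ would hold with $u=h^{-1}t$ and $w=h^{-1}v$. It follows that $A|G'$ is obtained from $A|G$ by one elementary unfolding for each cut translate. Distinct cut translates correspond to distinct vertices of $A|G$ of valence at least $3$, so there are at most $2r-2$ of them.

To finish, we show that $\theta(G')>\theta(G)$ whenever there is a cut translate. Otherwise one of the new edges, say $x_P$, is not in the image of $B|G'$. Then no translate of $\tilde G^B$ contains both a direction of $P$ and a direction of $Q\cup\{x\}$. Blow up $v$ to an edge $u$ separating these two sets of directions. The factor $B$ is elliptic in the one-edge splitting defined by $u$. The edge $u$ splits the boundary of the cut translate, and it splits $[y]$ for no direction $y$ at $v$. After translating we obtain $(*)$, so $G$ is terminal. This is a contradiction.
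\end{proof}

\begin{theorem}\label{volume}
If $B$ meets $A$ and $\vol(B|G)\le\vol(A|G)$, then $d_A(B,G)\le13$.
\end{theorem}

\begin{proof}
Let $H_0=A|G$ and $H=A|G^*$, with $G^*$ as in Lemma \ref{terminal}. Then $\vol(H)<(2r-1)\vol(H_0)$, so some edge $e$ of $H_0$ has at most $2r-2$ preimages in $H$.

We find primitive elements $c_1,c_2\in A$ such that $\ell_e(c_1)=0$, $d(c_1,c_2)\le2$, and $c_2$ is an embedded loop of $H$. If $e$ has at most $r-1$ preimages in $H$, let $c_1=c_2$ be an embedded loop avoiding them. Otherwise, since an elementary unfolding adds at most one preimage, there is an intermediate graph $H_1$ in which $e$ has exactly $r-1$ preimages. Let $c_1$ be an embedded loop of $H_1$ avoiding them. One of these edges, $e_1$, has at most two preimages in $H$. Let $c_2$ be an embedded loop of $H$ avoiding one of those preimages. Then $\ell_{e_1}(c_1)=0$ and $\ell_{e_1}(c_2)\le1$, and Lemma \ref{ball}(1) gives $d(c_1,c_2)\le2$.

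Let $a$ be as in Proposition \ref{center}. Since $G^*$ is terminal, there is a tree $(T')^A$ with edges $u$ and $u'$ such that $\ell_u(c_2)\le1$ and $\ell_{u'}(a)\le1$. If $r\ge3$, some primitive $k\in A$ has $\ell_u(k)=\ell_{u'}(k)=0$, and so $d(c_2,a)\le4$ by Lemma \ref{ball}(1). If $r=2$, the same bound follows from Lemma \ref{ball}(2).

Now $\pi_A(G)$ lies within $3$ of $c_1$, and $\pi_A(B)$ lies within $4$ of $a$. Therefore $d_A(B,G)\le3+2+4+4=13$.
\end{proof}

If $A$ and $B$ overlap, Theorem \ref{volume} applies to one of the pairs $(A,B)$ and $(B,A)$. This proves the last assertion of Theorem \ref{main}. We also obtain both projection axioms of \cite{BBF} with an absolute constant.

\begin{corollary}\label{triple}
If $A$ and $B$ are overlapping factors of rank at least $2$ and $C$ meets both, then $\min\{d_A(B,C),d_B(A,C)\}\le21$. For any fixed factors $B$ and $C$, only finitely many $A$ have $d_A(B,C)$ defined and greater than $21$.
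\end{corollary}

\begin{proof}
Fix $G$ in which $C$ is embedded. If $d_A(B,C)>21$, then $d_A(B,G)>13$ by Theorem \ref{diam}. Hence $\vol(A|G)<\vol(B|G)$ by Theorem \ref{volume}. Both statements follow.
\end{proof}

\section{Folding and uniform hyperbolicity}\label{hyperbolicity}

In this section $n\ge3$. We write $X\approx Y$ if $X\cup Y\subset\FF_n$ has diameter bounded by an absolute constant. In this notation a marked graph $G$ stands for $\pi(G)$, which has diameter at most $8$ by Lemma \ref{ball}. The length of an edge path $\gamma$ is denoted $|\gamma|$. We will verify the following criterion.

\begin{proposition}[{Bowditch \cite[Proposition 3.1]{Bow}}]\label{criterion}
Let $h\geq 0$ and let $\Gamma$ be a connected graph. Suppose that each pair of vertices $x,y$ is assigned a connected subgraph $\PP(x,y)$ containing $x$ and $y$, so that
\begin{enumerate}
\item $\PP(x,y)$ lies in the $h$-neighborhood of $\PP(x,z)\cup\PP(z,y)$ for all $x,y,z$, and
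\item $\PP(x,y)$ has diameter at most $h$ when $d(x,y)\le1$.
\end{enumerate}
Then $\Gamma$ is hyperbolic, and $\PP(x,y)$ is at bounded Hausdorff distance from every geodesic joining $x$ to $y$. Both constants depend only on $h$.
\end{proposition}

An \emph{unfolding} of a marked graph $G$ is a marked graph $G'$ together with a change of marking $G'\to G$ that maps edges to edges and sends the directions at each vertex onto at least two directions. By \cite{Sta83}, this map is a composition of folds, each identifying two edges with a common initial vertex. Every intermediate graph is again an unfolding of $G$, and each fold lowers the volume by one. We fix such a factorization and write $G'_i$ for the intermediate graph of volume $i$.

An unfolding \emph{carries} a free factor $A$ if the immersion $A|G\to G$ lifts to $G'$. In that case $A|G'=A|G$, and every $G'_i$ carries $A$ as well. To construct such an unfolding, extend a basis of $A$ to a basis of $F_n$. Then attach to $A|G$, at a base vertex, one loop spelling the reduced edge path of each new basis element. The factor $A$ is embedded in the resulting graph. Multiplying a new basis element by a high power of an element of $A$ makes the volume as large as we like. So, after folding, there are unfoldings carrying $A$ of every volume $s\ge\vol(G)$.

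The first lemma replaces the linear bound of \cite[Lemma 3.2]{BFhyp} by a logarithm to the base $n$. It is the source of the uniformity.

\begin{lemma}\label{log}
Let $c$ be simple, and let $e$ be an edge of a marked graph $G$ with $\ell_e(c)<n^k$, where $k\ge0$ is an integer. Then $c$ is within distance $8k+1$ of $\pi(G)$. In particular, $c\approx G$ if $c$ is represented by a closed path of length at most $100n\,\vol(G)$.
\end{lemma}

\begin{proof}
We induct on $k$. If $k=0$, then $c$ is conjugate into a member of $\pi(G)$. For $k\geq1$, take an unfolding $G'$ of $G$ in which the smallest free factor containing $c$ is carried and embedded. If $e$ has at most $n$ preimages in $G'$, let $H=G'$. Otherwise let $H$ be an intermediate graph in which $e$ has exactly $n$ preimages. In the first case $c$ avoids an edge of $H$. In the second case the loop of $c$ in $G$ lifts to $H$, so it crosses one of the $n$ preimages fewer than $n^{k-1}$ times. By induction, $c$ is within $8(k-1)+1$ of $\pi(H)$.

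Since $H$ has rank $n$, it has an embedded loop that crosses at most one of the preimages of $e$. By Lemma \ref{ball}, both $\pi(H)$ and $\pi(G)$ lie within $4$ of this loop. This completes the induction. For the last statement, some edge is crossed at most $100n<n^6$ times.
\end{proof}

\begin{lemma}\label{return}
Let $\gamma$ be an immersed edge path in a marked graph $G$ with $|\gamma|\ge4\vol(G)$. There are a natural edge $E$ and a subpath $\gamma'$ with $|\gamma'|\le7n|E|$ that traverses $E$ exactly twice, once at its beginning and once at its end. The two traversals may have either direction.
\end{lemma}

\begin{proof}
Discard the incomplete natural edges at the ends of $\gamma$. What remains has length $N>2\vol(G)$. Let $m_E$ be the number of its traversals of $E$. If the lemma fails, consecutive traversals of $E$ start more than $6n|E|$ apart, so $(m_E-1)|E|\le N/6n$. Summing over the natural edges gives
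$$N=\sum_E m_E|E|\le\vol(G)+\frac{3n-3}{6n}N<\vol(G)+\frac N2,$$
a contradiction.
\end{proof}

Lift $\gamma'$ to $\tilde G$. Its first and last natural edges are $\tilde E$ and $c\tilde E$ for some $c\ne1$. We call the pair $(E,c)$ a \emph{return} of $\gamma$. The element $c$ is represented by a closed subpath of $\gamma'$. If the two traversals have the same direction, this subpath is obtained by deleting one of them, and otherwise by deleting both. It traverses $E$ at most once. Hence $c$ is simple and $c\approx G$.

Now fix a marked rose $R$ with $n$ edges. A \emph{word} is an immersed edge path in $R$. None of the constants below depends on $R$. The next lemma says that a long word determines where an unfolding lies in $\FF_n$.

\begin{lemma}\label{position}
Let $G$ and $H$ be unfoldings of $R$ of the same volume $s$. If a word $\omega$ with $|\omega|\ge4s$ lifts to both $G$ and $H$, then $G\approx H$.
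\end{lemma}

\begin{proof}
We begin with a form of bounded cancellation \cite{Coo}. Let $f:\tilde K\to\tilde R$ be induced by an unfolding $K$ of volume $j$. A single fold maps a geodesic segment into the $1$-neighborhood of the segment with the image endpoints. Hence $f([p,q])$ lies in the $j$-neighborhood of $[f(p),f(q)]$ for all vertices $p,q$.

Suppose that $[p,q]$ and $[p',q']$ map isometrically onto the same segment of length greater than $2j$, with $f(p)=f(p')$ and $f(q)=f(q')$. The images of $[p,p']$ and $[q,q']$ stay within $j$ of the endpoints of this segment. So the midpoint of $[p,q]$ lies on neither of them, and it must lie on $[p',q']$. Thus \emph{the two segments have the same midpoint}.

Let $(E,c)$ be a return of the lift of $\omega$ to $G$, and put $j=\max\{n,\lceil|E|/3\rceil\}$. Note that $j\le s$. For $j\le i\le s$, the element $c$ is represented in $G_i$ by a closed path of length at most $7n|E|\le21ni$. By Lemma \ref{log},
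\begin{equation}\label{between}
c\approx G_i\qquad\text{for }j\le i\le s.
\end{equation}

We claim that also $c\approx H_j$. If $j=n$, then $H_j=R=G_j$. Otherwise $|E|\ge3j-2>2j$. A lift of $\omega$ to $\tilde R$ contains segments $\sigma$ and $c\sigma$ of length $|E|$, both inside a subsegment of length at most $7n|E|$. Lift this copy of $\omega$ to $\tilde H_j$, and let $\eta$ and $\eta'$ be the parts lying over $\sigma$ and $c\sigma$. By the preceding paragraph, $c\eta$ and $\eta'$ have the same midpoint. Hence $c$ moves the midpoint of $\eta$ by at most $7n|E|\le21nj$, and Lemma \ref{log} proves the claim.

Exchanging the roles of $G$ and $H$ gives an element $c'$ and an index $j'$. By symmetry we may assume that $j'\le j$. Then $c'\approx H_j$ by the analogue of \eqref{between}, and so $G\approx c\approx H_j\approx c'\approx H$.
\end{proof}

For a free factor $A$, let $\LL(A)$ be the set of words that lift to $A|R$. This set is closed under subwords and inversion. Its words lift to every unfolding of $R$ that carries $A$, and $\LL(A)\subset\LL(B)$ if $A$ is conjugate into $B$. Define
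$$L(A,B)=\max\big\{n,\ \sup\{|\omega|:\omega\in\LL(A)\cap\LL(B)\}\big\}\in\mathbb N\cup\{\infty\}.$$
For each integer $s\ge n$, choose an unfolding $G_A(s)$ of $R$ of volume $s$ that carries $A$. Since $\LL(A)$ contains arbitrarily long words, Lemma \ref{position} shows that any two choices are at uniformly bounded distance.

\begin{lemma}\label{paths}
Let $A,B,C$ be free factors, and let $s\le s'$ be integers with $s\geq n$.
\begin{enumerate}
\item If $s>\vol(A|R)$, then $G_A(s)\approx A$.
\item If $s'\le8s$, then $G_A(s)\approx G_A(s')$.
\item If $s\le L(A,B)$, then $G_A(s)\approx G_B(s)$.
\item If $L(A,B)\le s\le s'\le\min\{L(A,C),L(B,C)\}$, then $G_C(s)\approx G_C(s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The image of $A|R$ avoids some edge of $G_A(s)$.

(2) Fold $G_A(s')$ to a graph of volume $s$. An embedded loop of $G_A(s')$ has length at most $8s$, so by Lemma \ref{log} it is close to both graphs.

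(3) If $s\le8n$, both graphs are close to $R$ by (2). Otherwise, apply Lemma \ref{position} in volume $\lfloor s/4\rfloor$, and then use (2).

(4) By (2) we may assume that $s'>8s$. Put $m=\lfloor s'/4\rfloor$ and $G=G_C(m)$. Then $G\approx G_C(s')$, and it suffices to show that $G_s\approx G$. Choose words $\omega_1\in\LL(A)\cap\LL(C)$ and $\omega_2\in\LL(B)\cap\LL(C)$ of length $4m$. Lift them to $G$, and push the lifts forward to each $G_i$. Let $c_2$ be the element given by a return of $\omega_2$ in $G$, so that $c_2\approx G$.

Fix $i$ with $s\le i\le m$, and let $(E,c_1)$ be a return of $\omega_1$ in $G_i$. There are two cases. Suppose that $\omega_2$ traverses $E$ in $G_i$. Then the word spelled by $E$ lies in $\LL(A)\cap\LL(B)$, so $|E|\le s$. Hence $c_1$ is represented in $G_s$ by a closed path of length at most $7ns$, and $G_i\approx c_1\approx G_s$.

Suppose instead that $\omega_2$ does not traverse $E$. Then it can enter $E$ only in an initial or a terminal segment, so it crosses each edge of $E$ at most twice. Since $c_2$ is represented by a closed subpath of $\omega_2$, Lemma \ref{log} gives $G_i\approx c_2\approx G$.

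Thus each $G_i$ is uniformly close to $G_s$ or to $G=G_m$. Consecutive graphs are uniformly close by (2). It follows that $G_s\approx G$.
\end{proof}

\begin{theorem}\label{hyp}
There are absolute constants $\delta$ and $K$ such that, for all $n\ge3$, geodesic triangles in $\FF_n$ are $\delta$-slim. Moreover, suppose that $B$ is embedded in a rose $R$ and that $A$ is any free factor. Then each vertex of a geodesic from $A$ to $B$ is within $K$ of $\pi(G)$ for some unfolding $G$ of $R$ that carries $A$.
\end{theorem}

\begin{proof}
For vertices $A$ and $B$, put
$$\PP_0(A,B)=\{A,B\}\cup\bigcup_{s\ge L(A,B)}\big(\pi(G_A(s))\cup\pi(G_B(s))\big).$$
When $L(A,B)=\infty$ the union is empty, and $A\approx B$ by parts (1) and (3) of Lemma \ref{paths}. In general, parts (1)--(3) show that any two points of $\PP_0(A,B)$ are joined by a chain in $\PP_0(A,B)$ with uniformly bounded steps. So a neighborhood $\PP(A,B)$ of $\PP_0(A,B)$, of a fixed absolute radius, is connected.

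If $A$ and $B$ are equal or adjacent, then $L(A,B)=\infty$. This gives condition (2) of Proposition \ref{criterion}.

For condition (1), let $C$ be a third vertex. By symmetry it suffices to show that $G_A(s)$ is close to $\PP_0(A,C)\cup\PP_0(C,B)$ for each $s\ge L(A,B)$. This is clear if $s\ge L(A,C)$. Otherwise $G_A(s)\approx G_C(s)$ by Lemma \ref{paths}(3), and we are done if $s\ge L(C,B)$. In the remaining case,
$$L(A,B)\le s<m:=\min\{L(A,C),L(C,B)\}.$$
If $m$ is finite, Lemma \ref{paths}(4) gives $G_C(s)\approx G_C(m)$, and $\pi(G_C(m))$ lies in $\PP_0(A,C)\cup\PP_0(C,B)$. If $m=\infty$, parts (4) and (1) of that lemma give $G_C(s)\approx C$. Hence Proposition \ref{criterion} applies with an absolute constant $h$.

For the last statement, use the given rose $R$ in the construction. Since $\vol(B|R)<n$, we have $G_B(s)\approx B\approx R=G_A(n)$ for all $s$. Also $A\approx G_A(s)$ for large $s$. So $\PP(A,B)$ lies in a uniform neighborhood of $\bigcup_s\pi(G_A(s))$. By Proposition \ref{criterion}, so does every geodesic from $A$ to $B$.
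\end{proof}

This proves Theorem \ref{introhyp}.

\section{Bounded geodesic images}\label{BGI}

The Bounded Geodesic Image Theorem now follows from the fact that the projection to $\FF(A)$ is constant on the unfoldings that carry $A$.

\begin{proof}[Proof of Theorem \ref{introBGI}]
Let $\delta$ and $K$ be as in Theorem \ref{hyp}, enlarged so that they are integers, and put $\rho=K+\delta+4$. A factor that misses $A$ is within distance $4$ of $A$. Let $B$ and $C$ be vertices of $\gamma$, and let $Z$ be a vertex of $\gamma$ between them with $d(Z,A)>\rho$.

The vertex $Z$ is within $\delta$ of a geodesic $[A,B]$ or $[A,C]$; say the first. Choose a rose $R$ in which $B$ is embedded. By Theorem \ref{hyp}, there is a path of length at most $K+\delta$ from $Z$ to a vertex $V\in\pi(G)$, where $A|G=A|R$. Every vertex of this path meets $A$. Since $V$ is embedded in $G$, the set $\pi_A(G)=\pi_A(R)$ is contained in both $\pi_A(V)$ and $\pi_A(B)$. By \eqref{lip} and Theorem \ref{diam}, $d_A(Z,B)\le8\rho$.

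Call a vertex $Z$ of $\gamma$ between $B$ and $C$ \emph{good} if $d_A(Z,B)\le8\rho$ or $d_A(Z,C)\le8\rho$. The vertices $B$ and $C$ are good. We have shown that the vertices that are not good lie within $\rho$ of $A$, and hence in a subsegment of length at most $2\rho$. So there are vertices $Z$ and $Z'$, at most $2\rho+2$ apart along $\gamma$, with $d_A(Z,B)\le8\rho$ and $d_A(Z',C)\le8\rho$. Applying \eqref{lip} along $\gamma$ gives
$$d_A(B,C)\le16\rho+8(2\rho+3).\qedhere$$
\end{proof}

\section{Constructing projections of maximal diameter}\label{sharp}

It remains to show that Theorem \ref{diam} is optimal. Let $A$ have rank $r$ with $2\le r<n$, and let $a\in A$ be primitive. Write $F_n=A*\langle z\rangle*N$, where $N$ may be trivial, and put
$$b=z^2a,\qquad B=\langle b\rangle.$$
Then $B$ is a free factor. It is not disjoint from $A$, because $b$ is not primitive in $H_1(F_n)/H_1(A)$. So $B$ meets $A$.

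\begin{lemma}\label{family}
If $A=\langle a\rangle*Y$ and $w\in Y$, then $\langle aw\rangle\in\pi_A(T)$ for a splitting $T$ having $B$ as a vertex group.
\end{lemma}

\begin{proof}
Put $s=zaw$. Then $F_n=Y*\langle b\rangle*\langle s\rangle*N$ and $aw=sw^{-1}b^{-1}s$. Let $G$ consist of a rose for $Y$ and a rose for $\langle b,s\rangle*N$, joined by an edge $u$. The graph $A|G$ consists of the rose for $Y$, the edge $u$, and a loop spelling $sw^{-1}b^{-1}s$ attached at the other end of $u$. The separating edge $u$ of this graph defines the splitting $Y*\langle aw\rangle$. Let $T$ be obtained from $G$ by collapsing the petal $b$.
\end{proof}

In particular, $\pi_A(B)$ contains the image of $\langle aw\rangle$ under every automorphism of $A$ that fixes $a$.

\begin{theorem}\label{optimal}
The diameter of $\pi_A(B)$ is $4$ if $r=2$, and is $8$ if $r\ge3$.
\end{theorem}

\begin{proof}
Suppose that $r=2$. Write $A=\langle a,y\rangle$, with $a=\infty$ and $y=0$ in the Farey graph. The projection contains $ay^3$ and $a(a^3y)^3$, which have slopes $1/3$ and $10/3$. A path between them passes either through $\infty$ or through all of $1$, $2$ and $3$. In both cases it has length at least $4$.

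Now suppose that $r\ge3$. For the rest of the proof the ambient group is $A$. Choose a basis $a,y_1,\dots,y_{r-1}$, and put
$$Y=\langle y_1,\dots,y_{r-1}\rangle,\qquad Y'=\langle a^{2i}y_ia^{2i}:1\le i\le r-1\rangle,\qquad k=ay_1^2\cdots y_{r-1}^2.$$
The Whitehead graph of the pair $\{a,k\}$ is a single cycle. By Whitehead's lemma \cite{Sta99}, a connected Whitehead graph without cut vertices cannot arise from elements that are conjugate into a common proper free factor. Two rank one factors at distance at most $3$ do lie in a common factor. Hence $d(a,k)\ge4$.

Both $Y$ and $Y'$ are free complements of $\langle a\rangle$, and they are not conjugate, as one sees in homology. Distinct factors of corank one overlap. A vertex that misses $Y$ is either $Y$ or is conjugate to $\langle aw\rangle$ with $w\in Y$, and similarly for $Y'$.

We claim that $\langle a\rangle$ is the only vertex missing both. Let $w'\in Y'$ be nontrivial, and write $aw'$ as a cyclic word in $a$ and the $y_i$. If $w'$ has length one in the given basis of $Y'$, the exponent of $a$ is $1\pm4i$. Otherwise the cyclic word contains both a nonzero even power of $a$ and an odd power of $a$. In each case $a^{\pm1}$ occurs more than once, so $\langle aw'\rangle$ meets $Y$. This proves the claim.

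Fully irreducible automorphisms have unbounded orbits in the free factor complex \cite{BFhyp}. So there are automorphisms $\phi$ and $\phi'$ of $A$ that fix $a$, preserve $Y$ and $Y'$ respectively, and satisfy
$$d_Y(Y',\phi Y')>200,\qquad d_{Y'}(Y,\phi'Y)>200.$$
Put $\psi=\phi'\phi$, $Y_{2j}=\psi^jY$ and $Y_{2j+1}=\psi^jY'$. Then $d_{Y_l}(Y_{l-1},Y_{l+1})>200$ for all $l$. Each pair $\{Y_l,Y_{l+1}\}$ is the image of $\{Y,Y'\}$ under an automorphism fixing $a$, so only $\langle a\rangle$ misses both of its members.

We next use a standard argument; compare \cite{Man} and \cite[Section 6]{Tay}. Fix $i$. We show by induction on $l>i$ that $Y_i\ne Y_l$ and $d_{Y_l}(Y_i,Y_{l-1})\le21$. This is clear for $l=i+1$. If it holds for $l$, then $d_{Y_l}(Y_i,Y_{l+1})>179$. Hence $Y_i\ne Y_{l+1}$, and Corollary \ref{triple} gives $d_{Y_{l+1}}(Y_i,Y_l)\le21$. The same argument applies in the opposite direction, and so
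\begin{equation}\label{large}
d_{Y_l}(Y_i,Y_j)>158\qquad\text{whenever }i<l<j.
\end{equation}
Note also that if a vertex $p$ misses $Y_i$, then $p$ and $Y_i$ are embedded in a common marked graph. Their projections to $\FF(Y_l)$ therefore intersect whenever both are defined.

By Lemma \ref{family}, both $k$ and $\psi^4k$ lie in $\pi_A(B)$. Suppose that they are joined by a path with at most eight vertices. Its first vertex misses $Y_0$ and its last vertex misses $Y_8$. For $0<l<8$, some vertex of the path misses $Y_l$. For otherwise Theorem \ref{diam} would give $d_{Y_l}(Y_0,Y_8)\le80$, contrary to \eqref{large}.

There are nine factors $Y_0,\dots,Y_8$, so some vertex $p$ of the path misses two of them, say $Y_i$ and $Y_j$ with $i<j$. Then $p$ misses $Y_{i+1}$. This is clear if $j=i+1$, and otherwise its failure would give $d_{Y_{i+1}}(Y_i,Y_j)\le24$. Hence $p=\langle a\rangle$. But then the path has length at least $d(k,a)+d(a,\psi^4k)\ge8$, a contradiction. Thus $d(k,\psi^4k)\ge8$, and Theorem \ref{diam} gives equality.
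\end{proof}

Theorems \ref{diam}, \ref{volume} and \ref{optimal} together prove Theorem \ref{main}.

\begin{thebibliography}{HPW15}

\bibitem[Aou13]{Aou}
T.~Aougab, \emph{Uniform hyperbolicity of the graphs of curves}, Geom. Topol. \textbf{17} (2013), 2855--2875.

\bibitem[Beh06]{Be}
J.~Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

\bibitem[BBF15]{BBF}
M.~Bestvina, K.~Bromberg, and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 1--64.

\bibitem[BF14a]{BFhyp}
M.~Bestvina and M.~Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. \textbf{256} (2014), 104--155.

\bibitem[BF14b]{BFproj}
M.~Bestvina and M.~Feighn, \emph{Subfactor projections}, J. Topol. \textbf{7} (2014), 771--804.

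\bibitem[Bow14]{Bow}
B.~H. Bowditch, \emph{Uniform hyperbolicity of the curve graphs}, Pacific J. Math. \textbf{269} (2014), 269--280.

\bibitem[CRS14]{CRS}
M.~Clay, K.~Rafi, and S.~Schleimer, \emph{Uniform hyperbolicity of the curve graph via surgery sequences}, Algebr. Geom. Topol. \textbf{14} (2014), 3325--3344.

\bibitem[CU23]{CU}
M.~Clay and C.~Uyanik, \emph{Bounded projections to the $\mathcal Z$-factor graph}, arXiv:2306.17664 (2023).

\bibitem[Coo87]{Coo}
D.~Cooper, \emph{Automorphisms of free groups have finitely generated fixed point sets}, J. Algebra \textbf{111} (1987), 453--456.

\bibitem[GH19]{GH}
V.~Guirardel and C.~Horbez, \emph{Algebraic laminations for free products and arational trees}, Algebr. Geom. Topol. \textbf{19} (2019), 2283--2400.

\bibitem[HH24]{HaHe}
U.~Hamenst\"adt and S.~Hensel, \emph{Submanifold projections and hyperbolicity in $\Out(F_n)$}, arXiv:2403.18698 (2024).

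\bibitem[HM26]{HM}
M.~Handel and L.~Mosher, \emph{Relative free splitting and free factor complexes: An overview}, arXiv:2607.19249 (2026).

\bibitem[HV96]{HV}
A.~Hatcher and K.~Vogtmann, \emph{Isoperimetric inequalities for automorphism groups of free groups}, Pacific J. Math. \textbf{173} (1996), 425--441.

\bibitem[HPW15]{HPW}
S.~Hensel, P.~Przytycki, and R.~C.~H. Webb, \emph{$1$-slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. \textbf{17} (2015), 755--762.

\bibitem[HH17]{HiHo}
A.~Hilion and C.~Horbez, \emph{The hyperbolicity of the sphere complex via surgery paths}, J. Reine Angew. Math. \textbf{730} (2017), 135--161.

\bibitem[KR14]{KR}
I.~Kapovich and K.~Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. \textbf{8} (2014), 391--414.

\bibitem[Man13]{Man}
J.~Mangahas, \emph{A recipe for short-word pseudo-Anosovs}, Amer. J. Math. \textbf{135} (2013), 1087--1116.

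\bibitem[MM00]{MM}
H.~A. Masur and Y.~N. Minsky, \emph{Geometry of the complex of curves. II. Hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[SS00]{SS}
P.~Scott and G.~A. Swarup, \emph{Splittings of groups and intersection numbers}, Geom. Topol. \textbf{4} (2000), 179--218.

\bibitem[Sta83]{Sta83}
J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[Sta99]{Sta99}
J.~R. Stallings, \emph{Whitehead graphs on handlebodies}, Geometric group theory down under (Canberra, 1996), de Gruyter, Berlin, 1999, 317--330.

\bibitem[Tay14]{Tay}
S.~J. Taylor, \emph{A note on subfactor projections}, Algebr. Geom. Topol. \textbf{14} (2014), 805--821; arXiv:1307.1495.

\bibitem[Web15]{Webb}
R.~C.~H. Webb, \emph{Uniform bounds for bounded geodesic image theorems}, J. Reine Angew. Math. \textbf{709} (2015), 219--228.

\end{thebibliography}
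\end{document}
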